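\documentclass[11pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\nE}{\overline{\mathbf E}}
\newcommand{\A}{\mathbf A}
\newcommand{\M}{\mathbf M}
\newcommand{\J}{\mathbf J}
\newcommand{\R}{\mathbf R}
\newcommand{\Ent}{\mathbf H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\QQ}{\mathbb Q}
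\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\Env}{\mathrm P}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Uniform K-stability on log canonical pairs]{Uniform K-stability and coercivity of the Mabuchi functional on log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polarized projective log canonical pair is uniformly K-stable if and only if its Mabuchi functional is coercive, and that the two stability thresholds are equal. Previous results required klt singularities. Since a K-semistable normal pair is log canonical, no restriction on the singularities of such a pair remains. Beyond the klt case, a destabilizing sequence of potentials can lose all its energy at the non-klt locus. We reduce the lost energy to one-parameter families of potentials on log canonical centers, and then place these families back in the variety at a scale that test configurations detect.
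\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The variational approach to the Yau--Tian--Donaldson conjecture has two halves. The first passes from K-stability to coercivity of the Mabuchi functional, and the second from coercivity to a cscK metric. This paper concerns the first half. For smooth varieties, Li \cite{Li22} derived coercivity from uniform K-stability for models, Boucksom--Jonsson \cite{BJ25} and Darvas--Zhang \cite{DZ25} obtained equivalences, and Trusiani \cite{Tru26} showed that test configurations suffice. Han--Liu \cite{HL25} extended Li's theorem to klt varieties, assuming the envelope conjecture. That conjecture was then proved by Wu \cite{Wu26} and Fang--Han--Xia \cite{FHX26}, and the appendix of \cite{FHX26} applies it to the uniform Yau--Tian--Donaldson conjecture on klt varieties. For the second half in the klt case, see \cite{Liu26}.

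The singularities selected by K-stability are the log canonical (lc) ones. A K-semistable normal pair is lc \cite{Oda13,BHJ17}, and many uniformly K-stable pairs are not klt. For example, an lc pair with ample log canonical class is uniformly K-stable for all nearby polarizations \cite{BJ23}. Manifolds with a reduced boundary divisor, which are the setting for complete cscK metrics \cite{Don02,Sze06,Auv17}, are not klt either.

We work in the following setting. Let $(X,B)$ be a complex projective lc pair of dimension $n$, with $B$ an effective $\QQ$-divisor. Let $L$ be an ample $\QQ$-line bundle and $\omega\in c_1(L)$ a K\"ahler form. A smooth metric on $K:=K_X+B$ has a curvature form $\chi$ and an adapted measure $\mu$, whose mass is infinite unless the pair is klt. These data define the Mabuchi functional $\M=\M_\mu$ on the finite energy space $\cE^1$; see Section~\ref{sec:prelim}. Let $\cH^\NA$ be the space of non-Archimedean Fubini--Study functions, that is, of ample test configurations. Set
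\begin{align*}
\sigma(X,B;L)&=\sup\{\delta\in\RR:\ \M-\delta\J\text{ is bounded below on }\cE^1\},\\
\sigma^\NA(X,B;L)&=\sup\{\delta\in\RR:\ \M^\NA\ge\delta\J^\NA\text{ on }\cH^\NA\}.
\end{align*}
Thus $\M$ is \emph{coercive} if $\sigma>0$, and $(X,B;L)$ is \emph{uniformly K-stable} if $\sigma^\NA>0$.

\begin{theorem}\label{thm:main}
For every polarized projective lc pair,
\[
\sigma(X,B;L)=\sigma^\NA(X,B;L).
\]
In particular, $(X,B;L)$ is uniformly K-stable if and only if its Mabuchi functional is coercive.
\end{theorem}

\begin{remark}
There is no condition on the dimension or the structure of the non-klt locus. We do not treat the weights and the group actions allowed in \cite{HL25}, nor the regularity of minimizers of $\M$.
\end{remark}

For a manifold with a reduced boundary, the theorem gives estimates that are uniform as the cone angle tends to zero.

\begin{corollary}\label{cor:cone}
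Let $X$ be smooth and $D$ a reduced simple normal crossing divisor, and assume that $(X,D;L)$ is uniformly K-stable. There are $\delta,C,\ep_0>0$ such that the Mabuchi functional of $(X,(1-\ep)D)$ is at least $\delta\J-C$ for all $\ep\in[0,\ep_0]$. Hence its normalized minimizers have bounded energy as $\ep\to0$, and all their $L^1$ limit points lie in $\cE^1$.
\end{corollary}

In the klt case, potentials of bounded entropy form a strongly compact set \cite{BBEGZ19}, so a failure of coercivity produces a geodesic ray. This compactness is false for lc pairs. On a punctured curve, put mass $c$ at distance $c^{-2}$ in the cylindrical end. As $c\to0$, its entropy tends to zero but its energy does not. A destabilizing sequence may therefore converge to the trivial ray.

To control the lost energy, we slice a potential along successive lc places, using a formula for the energy and an extension theorem in place of the entropy. The slices descend to a finite cover of an lc center $Z$ and form a concave family over a cone. Polar coordinates on this cone reduce the problem to one-parameter families with weight $r^{\operatorname{codim}Z-1}dr$. After Galois averaging, such a family can be realized on $X$ at a fixed scale, where compactness holds.

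The slicing is an analytic counterpart of the refinements of Abban--Zhuang \cite{AZ22}, and the energy formula is a version of one due to Witt Nystr\"om \cite{WN14}. The regularization of entropy by an Aubin--Yau equation comes from Darvas--Zhang \cite{DZ25,DZ26}. The extension argument uses the $L^{2/b}$ method of Berndtsson--P\u aun \cite{BP10}.

\subsection*{Organization}
\begin{itemize}
\item Section~\ref{sec:prelim} collects facts from pluripotential theory and introduces the adjoint energy.
\item Section~\ref{sec:damped} proves the required inequality when $\mu$ is damped along the non-klt locus. It adapts known arguments.
\item Sections~\ref{sec:slicing} and~\ref{sec:centers} contain the slicing and the analysis on lc centers.
\item Section~\ref{sec:proof} removes the damping and proves Theorem~\ref{thm:main}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
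\begin{itemize}
\item We normalize $\ddc\log|z|^2=\delta_0$ and omit pullbacks. The sup norm is $\|\cdot\|$, and $dV$ is a smooth volume form on a resolution.
\item A measure is \emph{tame} if it has $L^p$ density on a resolution for some $p>1$. By \L ojasiewicz's inequality, pushforward by a dominant map is bounded from $L^p$ to some $L^{p'}$, $p'>1$.
\item A \emph{concave family} is a uniformly bounded family of functions that is pointwise concave in its parameter. It is locally Lipschitz in the sup norm on the interior of the parameter set.
\item $C$ never depends on the potentials, but may depend on the parameters chosen so far. A constant multiplying a small parameter, as in $C\eta$ or $C/k$, is independent of that parameter and of all later ones.
\item $\beta$ is a large integer. We write $\ep_\beta$ for a constant that tends to $0$ as $\beta\to\infty$ and is independent of the reference measures.
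\end{itemize}

\subsection{The Monge--Amp\`ere energy}
Let $\vt$ be a smooth semipositive form of positive volume on a normal projective variety of dimension $N$. Put $\vt_u=\vt+\ddc u$ and
\[
\E_\vt(u)=\frac1{(N+1)!}\sum_{j=0}^N\int u\,\vt_u^j\wedge\vt^{N-j},\qquad V_\vt=\frac1{N!}\int\vt^N .
\]
We write $\nE=\E/V_\vt$ and $\MA(u)=\vt_u^N/\int\vt^N$. For an arbitrary function $f$, let $\Env_\vt f$ be its $\vt$-psh envelope and set $\E_\vt(f)=\E_\vt(\Env_\vt f)$. This is increasing and concave in $f$. We omit $\vt$ when it is clear. The following facts are standard; see \cite{GZ17}.
\begin{enumerate}[(P1)]
\item $\int(v-u)\vt_v^N\le N!\,(\E(v)-\E(u))\le\int(v-u)\vt_u^N$.
\item If $\psi\le0$ is $C\vt$-psh, then $\int|\psi|\vt_u^N\le\int|\psi|\vt^N+CV_\vt\osc u$. For fixed $\vt$, this also holds for any fixed quasi-psh $\psi$ on a resolution.
\item For quasi-continuous $f$, the measure $\MA(\Env f)$ is carried by $\{\Env f=f\}$. If $u\le v$ are $\vt$-psh, then $\vt_u^N\le\vt_v^N$ on $\{u=v\}$.
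\item For tame $\nu$ and $q>0$, the equation $\MA(u)=e^{qu}\nu$ has a unique bounded solution. It dominates all subsolutions, and $u\ge-q^{-1}\log\|\nu\|_{L^p}-C$. If $\nu$ is the pushforward of $e^{-qf}\nu_0$, then $u$ is increasing and concave in $f$, by H\"older's inequality and the mixed Monge--Amp\`ere inequality.
\end{enumerate}

\begin{lemma}\label{lem:class}
\begin{enumerate}[$(1)$]
\item If $\vt\le\vt'\le(1+\eta)\vt$ with $\eta\le1$, and $f\le0$, then $\E_{\vt'}(f)=(1+O(\eta))\E_\vt(f)$, with a dimensional constant.
\item If $u\le0$ is $\vt$-psh, then $\log\int e^{-qu}dV\le C_q(1+|\nE(u)|)$, uniformly for $\vt$ bounded above.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $f$ is bounded. Let $w'=\Env_{\vt'}f$ and $w=\Env_\vt f=\Env_\vt w'$. Expanding gives $\E_{\vt'}(w)=(1+O(\eta))\E_\vt(w)$. By (P1) and (P3),
\[
0\le\E_{\vt'}(w')-\E_{\vt'}(w)\le\frac1{N!}\int(w'-w)\big((\vt'_w)^N-\vt_w^N\big)\le C\eta|\E_\vt(w)|.
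\]
(2) For $a\ge1$ and $v=\Env(au)$, (P3) gives $\sup v\ge\int v\,\MA(v)\ge a^{N+1}\int u\,\MA(u)$. Now use $u\ge v/a$ and the uniform Skoda estimate, with $a\gg q$.
\end{proof}

\subsection{The Mabuchi functional and the adjoint energy}
In this subsection the variety is normal and finite over a subvariety of $X$, so it carries $\omega$ and $\chi$. For a reference measure $\nu$, let $\M_\nu=\Ent_\nu+\R$, where
\begin{gather*}
\Ent_\nu(u)=\int\log\frac{\MA(u)}{\nu}\,\MA(u),\\
\R(u)=\frac1{\int\omega^N}\Big(\sum_{j=0}^{N-1}\int u\,\chi\wedge\omega_u^j\wedge\omega^{N-1-j}-N\,\nE(u)\int\chi\wedge\omega^{N-1}\Big).
\end{gather*}
We use $\J(u)=\sup u-\nE(u)$, which differs from Aubin's functional by a bounded amount. Note that $|\R|\le C\J$.

On $X$, let $\psi\ll0$ be $\omega$-psh with analytic singularities along the non-klt locus. Then $v_0=-(n+1)\log(-\psi)$ lies in $\cE^1$, and $e^{v_0}\mu$ has finite mass; compare \cite{BG14}. Since $\Ent_\mu(u)=\Ent_{e^{v_0}\mu}(u)+\int v_0\,\MA(u)$, the functional $\M$ is well defined and strongly lower semicontinuous on $\cE^1$, and $\M\ge-C(1+\J)$.

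\begin{lemma}\label{lem:convex}
Suppose that on a resolution $\Ric(\nu)+\chi=T-[G]$, where $T\ge0$ and $G$ is exceptional. Then $\M_\nu$ is convex along bounded psh geodesics.
\end{lemma}
\begin{proof}
Di Nezza--Lu \cite{DL22} proved that the K-energy of the resolution is convex in the big and nef class $[\omega]$. Up to a constant and a multiple of the affine functional $\E$, the difference between $\M_\nu$ and this K-energy is a positive multiple of $\sum_j\int u\,(T-[G])\wedge\omega_u^j\wedge\omega^{N-1-j}$. The contribution of $T$ is convex. That of $G$ vanishes, since $\omega^{N-1}$ has degree zero on each component of $G$.
\end{proof}

\begin{definition}
Put $\omega_\beta=\omega+\chi/\beta$. A function $v$ is \emph{admissible} for $(u,\nu)$ if $\int e^{\beta(v-u)}\nu\le1$. The \emph{adjoint energy} of $u$ is
\[
\A_\nu(u)=\sup\{\E_{\omega_\beta}(v):\ v\in\PSH(\omega_\beta)\text{ admissible for }(u,\nu)\}.
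\]
We also set $\M^\beta_\nu(u)=\beta\big(\A_\nu(u)/V_{\omega_\beta}-\nE(u)\big)$.
\end{definition}

If $u\le0$, admissible psh functions are bounded above by a constant. The maximum of two admissible functions is admissible after subtracting a constant.

Let $\J(u,v)=\int(v-u)\MA(u)-\nE(v)+\nE(u)\ge0$, and let $\E^*_\vt(\nu)=\sup_v(\nE_\vt(v)-\int v\,\nu)$. We use two estimates of Boucksom--Jonsson \cite{BJ23b}: the H\"older continuity of the twisted energy with respect to $\J(u,v)$, and the uniform differentiability of $\E^*_\vt$ in $\vt$. After Young's inequality, they read
\begin{gather}
|\R(u)-\R(v)|+|\J(u)-\J(v)|\le\sqrt\beta\,\J(u,v)+\ep_\beta\min\{\J(u),\J(v)\}+C,\label{eq:holder}\\
\big|\beta(\E^*_{\omega_\beta}-\E^*_\omega)(\MA(u))-\R(u)\big|\le\ep_\beta\J(u)+C.\label{eq:diff}
\end{gather}

\begin{lemma}\label{lem:beta}
\begin{enumerate}[$(1)$]
\item $\M_\nu^\beta(\varphi)\le\M_\nu(\varphi)+\ep_\beta\J(\varphi)+C$.
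\item Let $\nu$ be tame, $\varphi$ bounded, and $\MA(u)=e^{\beta(u-\varphi)}\nu$. Then $\Ent_\nu(u)+\beta\J(u,\varphi)=\beta(\nE(u)-\nE(\varphi))$, and
\[
\M^\beta_\nu(\varphi)\ge\M_\nu(u)+\beta\J(u,\varphi)-\ep_\beta\J(u)-C.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For admissible $v$, Jensen's inequality gives
\[
\Ent_\nu(\varphi)\ge\beta\int(v-\varphi)\MA(\varphi)\ge\beta\big(\nE_{\omega_\beta}(v)-\nE(\varphi)\big)-\beta(\E^*_{\omega_\beta}-\E^*_\omega)(\MA(\varphi)).
\]
Now apply \eqref{eq:diff}.

(2) The identity follows from the definitions. The function $v=\Env_{\omega_\beta}u$ is admissible. Choose $u'\in\cE^1(\omega)$ with the same Monge--Amp\`ere measure as $v$. By (P3), $\nE_{\omega_\beta}(v)=\E^*_{\omega_\beta}(\MA(u'))+\int u\,\MA(u')$. Hence \eqref{eq:diff} and \eqref{eq:holder} give
\[
\beta\big(\nE_{\omega_\beta}(v)-\nE(u)\big)\ge\beta\J(u',u)+\R(u')-\ep_\beta\J(u')-C\ge\R(u)-\ep_\beta\J(u)-C.
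\]
Adding $\beta(\nE(u)-\nE(\varphi))$ finishes the proof.
\end{proof}

\section{K-stability and damped measures}\label{sec:damped}

From now on, fix $\delta'<\delta$ such that $\M^\NA\ge\delta\J^\NA$ on $\cH^\NA$. We use the non-Archimedean theory of \cite{BJ22,BJ24}, which is summarized in \cite[Section~2]{HL25}. The envelope property holds on every normal projective variety \cite{Wu26,FHX26}. With $A$ the log discrepancy of $(X,B)$, we have $\M^\NA(\phi)=\int A\,\MA(\phi)+\R^\NA(\phi)$.

Let $\cY$ be an equivariant log resolution of a dominating model of $(X,B)$. Let $\mathcal D$ be the sum of its reduced central fiber and its horizontal crepant boundary. Then
\begin{equation}\label{eq:A}
A(v)=a_\cY(v)+A_{(\cY,\mathcal D)}(\tilde v),
\end{equation}
where $\tilde v$ is the Gauss extension of $v$ and $a_\cY$ is a PL function determined on $\cY$. The last term is nonnegative and vanishes on the components of $\cY_0$.

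\subsection{From test configurations to models}
The next statement is due to Trusiani \cite{Tru26} in the smooth case. See also Boucksom's appendix to that paper and the appendix of \cite{FHX26}. We include a proof because we need it for lc pairs.

\begin{proposition}\label{prop:models}
If $\phi=\Env(f)$ for a PL function $f$, then $\M^\NA(\phi)\ge\delta\J^\NA(\phi)$.
\end{proposition}
\begin{proof}
We may assume that $f>0$ is given by a line bundle $\cL$ on a normal dominating model $\cX$, compactified over $\PP^1$. Then $\cL$ is big. For a linearized very ample $\cA$, let $\mathfrak b_{k,i}$ be the base ideal of $k\cL+i\cA$. On a sufficiently high model, let $F_{k,i}$ and $M_{k,i}$ be the fixed and moving parts. After rescaling, $M_{k,i}$ defines $\phi_{k,i}\in\cH^\NA$, and $\phi_{k,i}\to\phi$ uniformly as $k\to\infty$ divisibly and $i/k\to0$.

Take $\cA$ so positive that it globally generates the sheaf of graded derivations of $\bigoplus\cL^k\otimes\cA^i$. This is possible because the sheaf does not change when $\cA$ is replaced by a power. Then local derivations of $\cO_\cX$ send $\mathfrak b_{k,i}$ into $\mathfrak b_{k,i+1}$. Fix a log resolution $\cY\to\cX$ with reduced exceptional divisor $G$. These derivations generate $T_\cY$ off $G$.

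Let $F$ be a vertical prime divisor, exceptional over $\cY$, with $F\cdot M_{k,i}^n>0$. For general sections $f_0,\dots,f_n$ of $k\cL+i\cA$, we have $\ord_Ff_0>0$, and the ratios $f_j/f_0$ are algebraically independent on $F$. So $\bigwedge_jd\log f_j$ has a simple pole along $F$. Writing this form in local coordinates on $\cY$ gives $A_\cY(F)=-\ord_F\det(\partial_lf_j/f_j)$. Since the negative part of $\mathcal D$ is supported on $G$,
\[
A_{(\cY,\mathcal D)}(F)\le(n+1)\ord_F(F_{k,i}-F_{k,i+1})+C\ord_FG.
\]
By \eqref{eq:A},
\begin{equation}\label{eq:fujita}
\int A\,\MA(\phi_{k,i})\le\int a_\cY\,\MA(\phi_{k,i})+Ck^{-n}(F_{k,i}-F_{k,i+1}+G)\cdot M_{k,i}^n .
\end{equation}
By differentiability of the volume \cite{BFJ09}, $k^{-n}G\cdot M_{k,i}^n\to G\cdot\langle\cL^n\rangle=0$. Moreover, $M_{k,i+1}-M_{k,i}=\cA+F_{k,i}-F_{k,i+1}$ and the moving parts are nef, so
\[
\sum_{i<\ep k}(F_{k,i}-F_{k,i+1})\cdot M_{k,i}^n\le M_{k,\ep k}^{n+1}-M_{k,0}^{n+1}-(n+1)\ep k\,\cA\cdot M_{k,0}^n .
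\]
Divided by $\ep k^{n+1}$, the right side tends to $\ep^{-1}(\vol(\cL+\ep\cA)-\vol(\cL))-(n+1)\cA\cdot\langle\cL^n\rangle$, which tends to $0$ with $\ep$. So the last term of \eqref{eq:fujita} tends to $0$ along a suitable sequence $(k,i)$. Since $a_\cY\le A$ is continuous, $\limsup\M^\NA(\phi_{k,i})\le\M^\NA(\phi)$ along that sequence.
\end{proof}

\begin{corollary}\label{cor:NA}
For $\phi\in\cH^\NA$ and $\eta>0$, there is $u\in\cH^\NA$ with $u\le\phi+A/\beta$ on divisorial valuations and
\[
\beta\big(\nE^\NA(u)-\nE^\NA(\phi)\big)+\R^\NA(u)\ge\delta\J^\NA(u)-\eta .
\]
\end{corollary}
\begin{proof}
Choose $\cY$ on which $\phi$ is determined, and let $\Sigma$ be the set of valuations given by the components of $\cY_0$. If $u\in\cH^\NA$ and $u\le\phi+A/\beta$ on $\Sigma$, the negativity lemma gives $u\le\phi+a_\cY/\beta\le\phi+A/\beta$ everywhere. The supremum $\phi^\beta$ of these $u$ is the Fubini--Study function of a rational divisorial norm. By \cite{BJ24}, it is the envelope of a PL function, and $\MA(\phi^\beta)$ is carried by the points of $\Sigma$ where $\phi^\beta=\phi+A/\beta$. Thus
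\[
\int A\,\MA(\phi^\beta)=\beta\int(\phi^\beta-\phi)\MA(\phi^\beta)\le\beta\big(\nE^\NA(\phi^\beta)-\nE^\NA(\phi)\big).
\]
Apply Proposition~\ref{prop:models}, and approximate $\phi^\beta$ uniformly from below.
\end{proof}

\subsection{Bounded geodesic rays}
Let $\psi\le0$ be any $C\omega$-psh function with analytic singularities whose poles contain the non-klt locus. The \emph{damped measures} $\mu_\ep=e^{\ep\psi}\mu$, $\ep>0$, are tame.

\begin{proposition}\label{prop:osc}
For $\delta''<\delta$ and $\eta>0$, there is $C$ such that $\M(\varphi)\ge\delta''\J(\varphi)-\eta\osc\varphi-C$ for all bounded $\omega$-psh $\varphi$.
\end{proposition}
\begin{proof}
Otherwise there are $\varphi_j$ with $\sup\varphi_j=0$ and $\M(\varphi_j)\le\delta''\J(\varphi_j)-\eta\osc\varphi_j-j$. Then $\J(\varphi_j)\to\infty$ and $\osc\varphi_j\le C\J(\varphi_j)$. Consider the unit speed geodesics from $0$ to $\varphi_j$. By Lemma~\ref{lem:convex} and (P2), $\Ent_{dV}\le C(1+t)$ along them. The compactness theorem of \cite{BBEGZ19} gives a limiting psh ray $\Phi=(\varphi_t)$ with
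\[
-Ct\le\varphi_t\le0,\qquad\J(\varphi_t)=t,\qquad\M(\varphi_t)\le\delta''t+C.
\]
The function $\Phi^\NA$ is a decreasing limit of elements of $\cH^\NA$. This follows from \cite{BBJ21} and the envelope property, as in \cite[Section~3.4]{HL25}, where the klt assumption is not used. On a resolution, $k\Phi^\NA$ lies below the PL function $\varphi_{\mathcal J}$ of the multiplier ideal $\mathcal J=\mathcal J(k\Phi)$. By Dini's lemma, there is $\phi\in\cH^\NA$ with $\Phi^\NA\le\phi\le(\varphi_{\mathcal J}+1)/k$. Let $u$ be given by Corollary~\ref{cor:NA} with error $\ep$, and let $\phi_t,u_t$ be the associated Fubini--Study rays. Then $\varphi_t\le\phi_t+C$, and
\[
\int_0^\infty e^{-2t}\int e^{k(\phi_t-\varphi_t)}dV\,dt<\infty,\qquad
\int_0^\infty e^{-\ep t}\int e^{\beta(u_t-\phi_t)}\mu_\ep\,dt<\infty .
\]
The first bound is the definition of $\mathcal J$. The second holds because $u\le\phi+A/\beta$ makes all log discrepancies of the integrand positive.

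Choose $\beta$, then $\ep$, then $k$. By H\"older's and Jensen's inequalities and (P2), along a sequence $t\to\infty$ we have
\[
\Ent_\mu(\varphi_t)\ge\beta'\int(u_t-\varphi_t)\MA(\varphi_t)-C(\ep+\beta/k)t-C,
\]
where $\beta'\to\beta$ as $k\to\infty$. Since $\Ent_\mu(\varphi_t)\le Ct+C$, we may replace $\beta'$ by $\beta$ and arrange that the total error is at most $t/\beta+C$. The integral equals $\nE(u_t)-\nE(\varphi_t)+\J(\varphi_t,u_t)$. By \eqref{eq:holder},
\[
(\M-\delta\J)(\varphi_t)\ge\beta\big(\nE(u_t)-\nE(\phi_t)\big)+(\R-\delta\J)(u_t)-\ep_\beta t-C.
\]
Taking slopes \cite{BHJ19} gives $\delta''-\delta\ge-\ep-\ep_\beta$, which is false for $\beta$ large and $\ep$ small.
\end{proof}

\begin{corollary}\label{cor:damped}
Let $\beta$ be large and put $\Lambda=(1-\delta'/\beta)V_{\omega_\beta}/V_\omega$. For every $\ep>0$, there is $C$ such that
\[
\A_{\mu_\ep}(\varphi)\ge\Lambda\E(\varphi)-C
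\]
for all bounded $\omega$-psh $\varphi$ with $\sup\varphi=0$.
\end{corollary}
\begin{proof}
Solve $\MA(u)=e^{\beta(u-\varphi)}\mu_\ep$. By (P4) and Lemma~\ref{lem:class}(2), $\osc u\le C(1+\J(\varphi))$. Fix $\delta''\in(\delta',\delta)$. Since $\M_{\mu_\ep}\ge\M$, Lemma~\ref{lem:beta}(2), Proposition~\ref{prop:osc} and \eqref{eq:holder} give $\M^\beta_{\mu_\ep}(\varphi)\ge(\delta''-\ep_\beta-C\eta)\J(\varphi)-C$. For $\beta$ large and $\eta$ small, the coefficient is at least $\delta'$. This is the assertion.
\end{proof}

The constant in Corollary~\ref{cor:damped} comes from a compactness argument, which gives no control as $\ep\to0$. The rest of the paper proves the inequality for $\ep=0$, with $\Lambda$ increased by $\ep_\beta/\beta$.

\section{Slicing along log canonical places}\label{sec:slicing}

\subsection{Strata}
\begin{definition}
A \emph{stratum of depth $i$} consists of a projective lc pair $(S,B_S)$ of dimension $n-i$, a morphism $\pi:S\to X$ with $K_S+B_S\sim_\QQ\pi^*K$, and $\pi$-semiample $\QQ$-line bundles $N_1,\dots,N_i$ whose sum is $\pi$-ample. The stratum of depth $0$ is $(X,B)$. The \emph{base} $W$ of a stratum is defined by the Stein factorization $S\xrightarrow{p}W\to X$.
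\end{definition}

Let $\mu_S$ be the adapted measure of the stratum. Fix forms $\theta_l\in c_1(N_l)$ with $\theta_l+C\omega\ge0$. For $\vt$ close to $\omega$ and small $\la\in\RR^i_{>0}$, the form $\vt^\la=\vt+\sum\la_l\theta_l\ge\omega/2$ lies in an ample class. For an $\omega^\la$-psh function $u$, we define $\A_\nu(u)$ using $\omega_\beta^\la$, and write $\A=\A_{\mu_S}$. All constants below are uniform in $\la$. By Lemma~\ref{lem:class}(1), it suffices to treat rational parameters.

\begin{lemma}\label{lem:fan}
Let $D$ be an lc place of $(S,B_S)$. The set of $(\la,x)\in\RR_{\ge0}^{i+1}$ for which $\la\cdot N-xD$ is $\pi$-pseudoeffective is the support of a finite rational simplicial fan. There are quasi-psh functions $h_{\la,x}\le0$, linear in $(\la,x)$ on each cone, with the following properties for each maximal cone $\Sigma$.
\begin{enumerate}[$(1)$]
\item There is an lc pair $S_\Sigma$ over $X$, crepant birational to $S$, on which $D$ is a $\QQ$-Cartier divisor. The classes $\la\cdot N-xD$ are relatively semiample on $S_\Sigma$ for $(\la,x)\in\Sigma$, and relatively ample at interior points.
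\item For small $(\la,x)\in\Sigma$, the form $\vt^{\la,x}=\vt^\la+\ddc h_{\la,x}$, computed off the poles, is semipositive on $S_\Sigma$. The map $w\mapsto w+h_{\la,x}$ identifies $\PSH(S_\Sigma,\vt^{\la,x})$ with the $\vt^\la$-psh functions whose Lelong number along $D$ is at least $x$.
\item On $S_\Sigma$, the function $\Psi=\partial_xh_{\la,x}$ equals $\log|s_D|^2$ for a smooth metric.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that the $N_l$ are Cartier. Let $\tilde S$ be a $\QQ$-factorial dlt model containing $D$. Let $P$ be the total space of $\bigoplus N_l^{-1}$ over $\tilde S$, with the boundary $B_P$ formed by $B_{\tilde S}$ and the coordinate hyperplanes. By semiampleness, $P$ is projective over $U=\operatorname{Spec}_X\bigoplus_\la\pi_*\cO(\la\cdot N)$. The pair $(P,B_P)$ is lc, and $K_P+B_P$ is $\QQ$-linearly trivial over $U$. In this situation $(P,B_P-\ep D)$ has a good minimal model over $U$, by \cite[Theorem~1.1]{Bir12} or \cite{HX13}. Hence $\bigoplus_{\la,x}\pi_*\cO(\la\cdot N-xD)$ is a finitely generated $\cO_X$-algebra.

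Finite generation gives a fan and a common resolution on which the moving parts are relatively semiample and linear on each cone \cite{KKL16}. Let $S_\Sigma$ be the ample model of an interior class. It is a birational contraction of $\tilde S$, so it carries an effective crepant boundary. On each ray of the fan, define $h$ as the normalized logarithm of a sum of squares of generating sections, twisted by a multiple of $L$, and extend linearly. Property (2) follows from Siu's decomposition, because the Lelong numbers of a positive current in a big class dominate the asymptotic vanishing orders \cite{Bou04}.

The $(\dim S)$-th root of $\vol(L+\la\cdot N-xD)$ is concave in $x$. It is smaller for $x>0$ than at $x=0$, since $L+\la\cdot N$ is ample on $S$. So it is strictly decreasing, and $D$ is not contracted on $S_\Sigma$. The remaining fixed components are contracted, which gives (1) and (3).
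\end{proof}

By adjunction, the normalization of $D\subset S_\Sigma$, with the classes on the rays of $\Sigma$, is a stratum of depth $i+1$. Its measure is the residue of $\mu_S$, and its parameter is $(\la,x)\in\Sigma$.

We call $D$ \emph{horizontal} if it dominates $W$; then $x\le C|\la|$ on the fan. Otherwise $D$ is \emph{vertical}, the fan covers $\RR^{i+1}_{\ge0}$, and we put $\psi_D=h_{0,1}$. This is a $C\omega$-psh function on $W$ with Lelong number $1$ along $D$. By linearity on the cones containing $(0,1)$,
\begin{equation}\label{eq:izumi}
h_{\la,c}\le\tfrac c2\psi_D\qquad\text{if }|\la|\ll c.
\end{equation}

Fix $\la$ and write $h_x=h_{\la,x}$. For a $\vt^\la$-psh function $u$, define
\[
u_{[x]}=\Env_{\vt^{\la,x}}(u-h_x),\qquad u^x=u_{[x]}|_D .
\]
We call $u^x$ the \emph{slice} of $u$ at $x$. Thus $u_{[x]}+h_x$ is the largest psh function below $u$ with Lelong number at least $x$ along $D$. We have $\inf u\le u_{[x]}\le\sup u+C$. On each cone, $u_{[x]}$ is jointly concave in $(\la,u,x)$.

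\subsection{Slicing the energy and the adjoint energy}
\begin{proposition}\label{prop:slice}
For bounded $u$ and small $c$,
\[
\E(u)=\E(u_{[c]})+\int_0^c\E(u^x)\,dx+O(1).
\]
If $D$ is horizontal and $c$ is the largest value of $x$, the term $\E(u_{[c]})$ is absent.
\end{proposition}
\begin{proof}
Let $N=\dim S$, and let $x$ and $x+s$, $s>0$, be interior to one cone. Put $g=u_{[x]}-u_{[x+s]}$, so that $\|g\|=O(s)$ by concavity. Write $\ddc\Psi=[D]-\Theta$, and let $T_0,T_1$ be the curvature currents of $u_{[x]},u_{[x+s]}$. Then $T_0-T_1=s\Theta+\ddc g$. Decompose $g=s\Psi+(g-s\Psi)$. Multilinearity of the energy pairing and the Poincar\'e--Lelong formula give
\[
\E(u_{[x]})-\E(u_{[x+s]})=s\,\E(u^x)+\frac s{N!}\int\Psi\,(\vt^{\la,x})^N+\frac1{(N+1)!}\sum_{j=0}^Na_j+O(s^2),
\]
where $a_j=\int(g-s\Psi)\,T_0^j\wedge T_1^{N-j}$. Since $u_{[x+s]}=\Env(u_{[x]}-s\Psi)$, we have $a_j\ge0$, and $a_0=0$ by (P3). Integration by parts gives
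\[
a_{j+1}-a_j=-\int dg\wedge d^cg\wedge T_0^j\wedge T_1^{N-1-j}+O(s^2)\le O(s^2).
\]
So every $a_j$ is $O(s^2)$, and $\frac d{dx}\E(u_{[x]})=-\E(u^x)+O(1)$, where $O(1)$ is independent of $u$.

At the walls and at $x=0$, concavity of $u_{[x]}+h_x\le u$ shows that the uniformly bounded functions $u_{[x]}$ vary continuously, locally uniformly off the poles. So their energy is continuous there. At the largest value of $x$ in the horizontal case, the volume tends to zero, and so does the energy. It remains to integrate in $x$.
\end{proof}

The formula extends to unbounded $u$ by decreasing limits. We next extend admissible functions from a slice.

\begin{lemma}\label{lem:extension}
Let $u\le0$ be bounded and $\omega^\la$-psh, and let $\eta>0$ be small. Let $x$ be interior to the interval cut out by $\Sigma$, at distance $e$ from its ends. Let $w\in\PSH(D,\omega_\beta^{\la,x})$ be admissible for $(u^x,\mu_D)$. Then there is $v\in\PSH(S,\omega_\beta^\la)$ with
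\[
v^x\ge w-C,\qquad\int e^{\beta((1+\eta)v-u)}\mu_S\le C/e .
\]
\end{lemma}
\begin{proof}
Work on $S_\Sigma$. Put $\vt=\omega_\beta^{\la,x}$, $\kappa=\eta\beta e$ and $\gamma=(1+\kappa^2\Psi^2)^{-1}$. Let $k=b\beta$ be large and divisible, and let $G$ be the ample line bundle with curvature $k(1+\eta)\vt$. Fix an ideal $\mathfrak c$ that is nonzero on $D$, vanishes on all other lc centers, and restricts into the conductor of $D$.

{\bf Step 1:} Show that every $\tau\in H^0(D,\mathfrak cG)$ has an extension $\sigma$ with
\begin{equation}\label{eq:BP}
I(\sigma):=\int|\sigma|^{2/b}e^{-\beta u_{[x]}}\gamma\,\mu_S\le\frac C\kappa\int_D|\tau|^{2/b}e^{-\beta u^x}\mu_D .
\end{equation}
By Serre vanishing, $\tau$ extends to a section of $\mathfrak cG$, for which $I$ is finite. Choose an extension $\sigma$ that minimizes $I$. Give $G-K$ the weight $\phi=(1-1/b)\log|\sigma|^2+\beta u_{[x]}$. Its curvature is at least $\eta\beta\vt$. This dominates $\pm\kappa\Theta$, because $\vt\pm e\Theta\ge0$. Under this curvature condition, the Ohsawa--Takegoshi theorem \cite[Theorem~2.8]{Dem16} gives an extension $\sigma'$ with
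\[
\int|\sigma'|^2e^{-\phi}\gamma\,\mu_S\le\frac C\kappa\int_D|\tau|^2e^{-\phi}\mu_D .
\]
Here the theorem is applied on a smooth affine open set where $D$ is smooth and is the whole boundary. The section $\sigma'$ extends to $S_\Sigma$ by the $L^2$ bound and normality. H\"older's inequality gives
\[
I(\sigma)\le I(\sigma')\le\Big(\int|\sigma'|^2e^{-\phi}\gamma\,\mu_S\Big)^{1/b}I(\sigma)^{1-1/b},
\]
and \eqref{eq:BP} follows.

{\bf Step 2:} Pass to the limit $k\to\infty$.

For large $k$, the extra class $k\eta\vt$ contains any fixed ample class and any fixed effective divisor on a resolution of $D$. So extension from a point $y$ outside a fixed divisor gives $\tau\in H^0(D,\mathfrak cG)$ with $\int|\tau|^2e^{-kw}\mu_D\le1$ and $|\tau(y)|^2\ge e^{kw(y)-o(k)}$. Choose a countable set of such points $y$ over which the graph of $w$ is dense. Linear combinations and a diagonal argument give sections $\tau_k$ with the same integral bound and with $\liminf k^{-1}\log|\tau_k(y)|^2\ge w(y)$ at all these points. By H\"older's inequality for the measure $e^{\beta(w-u^x)}\mu_D$,
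\[
\int|\tau_k|^{2/b}e^{-\beta u^x}\mu_D\le\big(\sup e^{\beta(w-u^x)}\big)^{1/b}\longrightarrow1 .
\]
Let $\sigma_k$ be the extensions from Step 1, and let $v_0$ be an $L^1$ limit point of $k^{-1}\log|\sigma_k|^2$. Upper semicontinuity gives $v_0|_D\ge w$. Fatou's lemma gives $\int e^{\beta(v_0-u_{[x]})}\gamma\mu_S\le C/\kappa$.

Set $v=v_0/(1+\eta)+h_x$. Then $v^x\ge w/(1+\eta)\ge w-C$, and $(1+\eta)v-u\le v_0-u_{[x]}+\eta h_x$. Finally $h_x=h_{x-e}+e\Psi\le e\Psi$, so $e^{\beta\eta h_x}\le e^{\kappa\Psi}\le C\gamma$.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $u$ and $\eta$ be as above, and let $c$ be small. There is $v\in\PSH(S,\omega_\beta^\la)$ such that $(1+\eta)v$ is admissible for $(u,\mu_S)$ and
\[
\int_0^c\E(v^x)\,dx\ge(1+C\eta)\int_0^c\A(u^x)\,dx-C .
\]
\end{proposition}
\begin{proof}
The fan divides $(0,c)$ into boundedly many intervals, and it suffices to treat one of them, say $(a,a')$. Let $\xi(t)=a+(a'-a)/(1+e^{-t})$. For $s\in[0,1]$, put $x_j=\xi(\eta(j+s))$, $j\in\mathbb Z$, and let $e_j$ be the distance from $x_j$ to $\{a,a'\}$. By averaging over $s$, we can choose $s$ such that
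\[
\sum_j\frac{x_{j+1}-x_{j-1}}2\A(u^{x_j})\ge(1+C\eta)\int_a^{a'}\A(u^x)\,dx-C .
\]
After a slight perturbation, the $x_j$ are rational. Apply Lemma~\ref{lem:extension} to admissible functions $w_j$ with $\E(w_j)\ge\A(u^{x_j})-1$, and call the results $v_j$. Let $v$ be the upper envelope of the functions $v_j+2\beta^{-1}\log e_j-C$. Since $\sum e_j\le C$, the function $(1+\eta)v$ is admissible for large $C$.

At $x=(1-t)x_j+tx_{j+1}$, concavity gives $v^x\ge(1-t)w_j+tw_{j+1}-C(1+|\log e_j|)$. The forms at $x$, $x_j$ and $x_{j+1}$ agree up to a factor $1+C\eta$. The result follows from Lemma~\ref{lem:class}(1), the concavity of $\E$, and the integrability of the logarithm.
\end{proof}

\subsection{Splitting off one lc place}
\begin{proposition}\label{prop:split}
Let $u\le0$ be bounded and $\omega^\la$-psh, and let $\eta>0$ be small.
\begin{enumerate}[$(1)$]
\item If $D$ is horizontal, then $\A(u)\ge(1+C\eta)\int\A(u^x)\,dx-C$.
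\item Let $D$ be vertical, let $c>0$ be small, and fix $\nu=e^\psi\mu_S$ with $\psi\le0$ quasi-psh. Put
\[
c'=\eta c/4,\qquad u'=\Env(\min\{0,u-c'\psi_D\}),\qquad\nu'=e^{\beta c'\psi_D}\nu .
\]
There is $x_0=x_0(c,\eta)\in(0,c/4)$ such that, for $|\la|\ll c$,
\begin{align}
\A_\nu(u)&\ge(1+C\eta)\Big(\A_{\nu'}(u')+\int_0^c\A(u^x)\,dx\Big)-C,\label{eq:splitA}\\
\E(u')&\ge(1+C\eta)\E(u)-\int_0^{x_0}\E(u^x)\,dx-C.\label{eq:splitE}
\end{align}
\end{enumerate}
\end{proposition}
\begin{proof}
Let $v$ be given by Proposition~\ref{prop:lift}. By homogeneity and Lemma~\ref{lem:class}(1), $\E((1+\eta)v)\ge(1+C\eta)\E(v)-C$. So (1) follows from Proposition~\ref{prop:slice}.

For \eqref{eq:splitA}, let $v'$ be psh and admissible for $(u',\nu')$. Since $u'+c'\psi_D\le u$, the function $v'+2c'\psi_D$ is admissible for $(u,\nu)$. It equals $(1+\eta)v_1$, where
\[
v_1=\frac{v'+\eta\frac c2\psi_D}{1+\eta}\in\PSH(\omega_\beta^\la).
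\]
By \eqref{eq:izumi}, $v'_{[c]}+h_c\le\min\{v',\frac c2\psi_D+C\}\le v_1+C$. So $\E((v_1)_{[c]})\ge\E(v'_{[c]})-C\ge\E(v')-C$. Applying Proposition~\ref{prop:slice} to $\max\{v,v_1\}$ now gives \eqref{eq:splitA}.

For \eqref{eq:splitE}, note that $u'\ge u$. By Proposition~\ref{prop:slice}, it suffices to prove
\begin{equation}\label{eq:small}
\int_0^{x_0}\E((u')^x)\,dx\ge-C\eta|\E(u)|-C .
\end{equation}
Put $w=\max\{u',x_0\psi_D/\eta\}$. We claim that $w^x\le((1-\eta)u')^x$ for $x\le x_0$. By decreasing approximation \cite{CGZ13}, we may assume for this claim that $u'$ is continuous. Let $g=w_{[x]}+h_x\le w$ and $\phi=(1-\eta)u'+x_0\psi_D$. On the boundary of the open set $O=\{u'>x_0\psi_D/\eta\}$, we have $g\le u'=\phi$. So the function equal to $\max\{g,\phi\}$ on $O$ and to $\phi$ elsewhere is psh. It lies below $(1-\eta)u'$, has Lelong number at least $x$, and dominates $g$ near $D$. This proves the claim.

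Passing from $u'$ to $(1-\eta)u'$ raises both terms of the slicing formula, and raises their sum by at most $C\eta|\E(u)|+C$. So the left side of \eqref{eq:small} is at least $\E(w)-C\eta|\E(u)|-C$. It remains to bound $\E(w)$. Write $\vt=\omega^\la$. By (P3) and (P1),
\[
\int|\psi_D|\,\vt_{u'}^N\le\frac1{c'}\int(u'-u)\,\vt_{u'}^N+C\le\frac C{c'}|\E(u)|+C .
\]
Since $u'\le w\le0$ and $\ddc\psi_D\ge-C\vt$, integration by parts gives $\int|\psi_D|\vt_w^N\le\int|\psi_D|\vt_{u'}^N+C|\E(u')|$. Hence
\[
|\E(w)|\le\int|w|\,\vt_w^N\le\frac{x_0}\eta\int|\psi_D|\,\vt_w^N\le\frac{Cx_0}{\eta c'}|\E(u)|+C .
\]
Taking $x_0=\eta^2c'$ proves \eqref{eq:small}.
\end{proof}

\section{The inequality on log canonical centers}\label{sec:centers}

\subsection{Descent to the base}
Let $S$ be a stratum with base $W$ of dimension $d$, and let $F$ be a general fiber of $p$, of dimension $f$. Put $\rho(\la)=(\la\cdot N)^f\cdot F/f!$.

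\begin{lemma}\label{lem:pullback}
For bounded $w\in\PSH(W,\vt)$, we have $\E_{\vt^\la}(w)=\rho(\la)\big(\E_\vt(w)+O(|\la|\,\|w\|)\big)$. In particular, $V_{\vt^\la}$ is comparable to $\rho(\la)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:class}(1), we may add $C\omega$ to each $\theta_l$ and so assume $\theta_l\ge0$. Expand the energy in $\la$. The terms of degree less than $f$ vanish, and those of degree $f$ sum to $\rho(\la)\E_\vt(w)$. A term with multi-index $I$, $|I|>f$, is bounded by $C\|w\|\la^I\int\omega^{d+f-|I|}\wedge\theta^I$. Suppose this integral is nonzero. The basis exchange property, applied at a general point where the integrand is positive, gives $I'\le I$ with $|I'|=f$ and $\omega^d\wedge\theta^{I'}\ne0$. Then $\la^I\le C|\la|\rho(\la)$.
\end{proof}

The next lemma is a relative form of Demailly's approximation.

\begin{lemma}\label{lem:demailly}
Let $p:Y\to Z$ be a surjective morphism of projective varieties with irreducible general fiber, and let $(Y,\omega_Y)$ be a K\"ahler manifold. Let $\vt\ge0$ be the curvature of an ample $\QQ$-line bundle $L'$ on $Z$. There are $\alpha,k_0>0$ and a $C\vt$-psh function $\psi_H\le0$ on $Z$ with the following property. For $k$ divisible and every bounded $(\vt+\omega_Y/k)$-psh function $u\le0$, there are sections $\tau_j\in H^0(Z,(k+k_0)L')$ such that $\bar u=k^{-1}\log\sum|\tau_j|^2$ satisfies
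\[
u+\psi_H/k-C_k\le\bar u\le0,\qquad\int_Ye^{\alpha k(\bar u-u)}dV\le C_k .
\]
\end{lemma}
\begin{proof}
Fix a sufficiently ample $A$ on $Y$. Let $\sigma_j$ be an orthonormal basis of $H^0(Y,kL'+A)$ for the norm $\int|\sigma|^2e^{-ku}dV$. By the Ohsawa--Takegoshi theorem, $C^{-1}e^{ku}\le\sum|\sigma_j|^2\le C_k$.

Embed the torsion-free sheaf $p_*A$ in a sum of copies of a power of $L'$, and let $|\sigma|_z$ be the norm of the image of $\sigma$ at $z$. General sections of $A$ define a rational map $\Pi:Y\dashrightarrow\PP^{\dim Y-\dim Z}$ that is finite on general fibers. Choose a divisor $H=\{s_H=0\}$ in a multiple of $L'$, with $|s_H|\le1/2$, outside which the fibers are smooth and irreducible, $\Pi$ is finite on them, and the embedding has constant rank.

For $z\notin H$, the field norm under $\Pi$ of a nonzero section on the fiber is a nonzero polynomial of fixed degree. Let $Q_{\sigma,z}$ be this polynomial, scaled to have unit coefficient vector. \L ojasiewicz's inequality on the bundle $p_*A$ gives an integer $l$, independent of $k$, such that for $y\in p^{-1}(z)$,
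\[
|s_H|^l\,|\sigma|_z\,|Q_{\sigma,z}(\Pi y)|\le|\sigma(y)|\le|s_H|^{-l}|\sigma|_z .
\]
Set $\bar u=k^{-1}\log\big(|s_H|^{2l}\sum|\sigma_j|_z^2\big)-C_k$ and $\psi_H=\log|s_H|^{4l}$. The pointwise bounds follow. Moreover $e^{k(\bar u-u)}\le\sum_j|\sigma_j|^2e^{-ku}|Q_{\sigma_j,z}|^{-2}$. Since $(p,\Pi)_*dV$ is tame, a fixed small power of $|Q_{\sigma,z}|^{-1}$ has uniformly bounded integral. The Cauchy--Schwarz inequality gives the integral bound.
\end{proof}

We call a stratum \emph{minimal} if it has no horizontal lc place. On a minimal stratum, choose lc places $D_1,\dots,D_s$, one for each lc center, and put $\psi=\sum\psi_{D_j}$. For $\ep>0$, the measure $\nu=e^{\ep\psi}\mu_S$ is tame. Its pushforward is $\nu_W=e^{\ep\psi}\mu_W$, where $\mu_W=p_*\mu_S$.

\begin{lemma}\label{lem:descent}
Let $S$ be minimal and let $\ep,\eta>0$. There is a concave operator $u\mapsto w$, from bounded functions $u\le0$ on $S$ to bounded $\omega$-psh functions $w\le0$ on $W$, with the following property. If $\la$ is small and $u$ is $\omega^\la$-psh, then
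\begin{align}
\rho(\la)\|w\|&\le C(1+|\E(u)|),\label{eq:da}\\
\E(u)&\le\rho(\la)\E(w)+C\eta|\E(u)|+C,\label{eq:db}\\
\A_\nu(u)&\ge\rho(\la)\A_{\nu_W}(w)-C\eta|\E(u)|-C.\label{eq:dc}
\end{align}
\end{lemma}
\begin{proof}
Choose $q$ large, then $k\gg q$, and then require $|\la|\ll1/k$. Let $w_0$ be the $(1+\eta)\omega$-psh solution on $W$ of
\[
\MA(w_0)=e^{qw_0}\,p_*(e^{-qu}dV).
\]
Then $w_0\le C$, and we set $w=\Env_\omega(w_0-C)$. This is concave in $u$ by (P4). By (P4) and Lemma~\ref{lem:class}(2), $\|w_0\|\le C_q(1+|\nE(u)|)$, which gives \eqref{eq:da}.

Apply Lemma~\ref{lem:demailly} on a resolution of $S$. The measure $p_*(e^{q(\bar u-u)}dV)$ has uniformly bounded $L^p$ norm, so it is at most $C\,\MA(u_0)$ for a uniformly bounded $\omega$-psh function $u_0$. Then $\bar u+\frac\eta2u_0-C$ is a subsolution of the equation for $w_0$. Hence $u\le w_0-\psi_H/k+C$. By (P1) and (P2) for the form $\vt=\omega^\la+2\eta\omega$,
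\[
\E_\vt(u)\le\E_\vt(w_0)+Ck^{-1}\rho(\la)\|w_0\|+C .
\]
Now \eqref{eq:db} follows from Lemmas~\ref{lem:class}(1) and~\ref{lem:pullback} and the bound on $\|w_0\|$. In particular, $\rho(\la)|\E(w)|\le2|\E(u)|+C$.

Let $v$ be psh and admissible for $(w,\nu_W)$. After replacing it by $\max\{v,\inf w\}-C$, we have $\|v\|\le\|w\|+C$. By H\"older's inequality,
\[
\int e^{\beta((1-\eta)v+\eta w-u)}\nu\le\Big(\int e^{\beta(w-u)/\eta}\nu\Big)^\eta\le C,
\]
since $\int e^{q(w-u)}dV\le1$ and $q$ is large. So $(1-\eta)v+\eta\Env_{\omega_\beta}w-C$ is admissible for $(u,\nu)$. Its energy on $W$ is at least $\E(v)-C\eta|\E(w)|-C$. Lemma~\ref{lem:pullback} gives \eqref{eq:dc}.
\end{proof}

\subsection{One-parameter families}
Let $S$ be a minimal stratum of positive depth, obtained from $X$ by repeated use of Lemma~\ref{lem:fan}. Put $Z=\pi(S)$ and $m=n-\dim Z$. The following inequality is where K-stability of $X$ constrains the center $Z$.

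\begin{proposition}\label{prop:radial}
There is $\Lambda'=\Lambda+\ep_\beta/\beta$ with the following property. For all $\ep,\eta>0$, there is $C$ such that every concave family $(w_r)_{0<r<4}$ of nonpositive $\omega$-psh functions on $W$ satisfies
\begin{equation}\label{eq:radial}
\int_0^1\big(\A_{\nu_W}(w_r)-\Lambda'\E(w_r)+\eta\|w_r\|\big)\,r^{m-1}dr\ge-C\max_{1/2\le r\le2}\|w_r\|-C .
\end{equation}
\end{proposition}

We record three geometric facts.
\begin{enumerate}[(G1)]
\item Every lc place of an snc pair is obtained by blowing up intersections of coefficient one components. By induction, $S$ is crepant birational to such an intersection $S'$ on a log resolution of $(X,B)$, and $S'$ is minimal among those dominating $Z$. Blowing up $S'$ gives an lc divisor $E$ on a log resolution $Y$. It is a projective bundle over $S'$, so it has center $Z$ and base $W$. The product of $\nu$ with a fiberwise Fubini--Study measure is a tame measure $\nu_E\le C\mu_E$ with pushforward $\nu_W$.
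\item In Koll\'ar's terminology, $S$ is the source and $W$ the spring of $Z$. By \cite[Theorem~4.45]{Kol13}, the extension $\mathbb C(W)/\mathbb C(Z)$ is Galois, and every element of its group $\Gamma$ lifts to a crepant birational self-map of $(S,B_S)$ over $Z$. Such a map multiplies $\mu_S$ by a positive constant. Since $\Gamma$ is finite, $\mu_W$ is $\Gamma$-invariant.
\item On a resolution of $W$, the current $\Ric(\mu_W)+\chi$ is positive up to an exceptional divisor. This is the analytic form of Kawamata's subadjunction \cite{Kaw98}. Indeed, let $\Delta^+-\Delta^-$ be the crepant boundary on a smooth model of $S$. Positivity of the relative Bergman metric twisted by $\Delta^+$ \cite{BP08,BP10} gives $[\Delta^-]+p^*(\Ric(\mu_W)+\chi)\ge0$, and $\Delta^-$ is exceptional over $S$. So Lemma~\ref{lem:convex} applies to $\M_{\mu_W}$.
\end{enumerate}

We first treat invariant families at a single scale.

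\begin{lemma}\label{lem:scale}
For $\ep,\eta>0$, there is $C$ with the following property. Let $(u_r)_{0\le r\le1}$ be a concave family of $\Gamma$-invariant $\omega$-psh functions on $W$, with $-T\le u_r\le0$ and $u_1=0$. Then
\[
\int_0^1\big(\A_{\nu_W}(u_r)-\Lambda\E(u_r)\big)\,r^{m-1}dr\ge-\eta T-C .
\]
\end{lemma}
\begin{proof}
We may assume $T\ge1$. We choose, in this order and independently of the family, $q$ large, $k$ large, $c$ small and $\ep'$ small. We write $o(T)$ for an error bounded by $\eta'T+C$, where these choices make $\eta'$ arbitrarily small. Slices are taken along the lc place $E$ of $X$ from (G1). For this place $h_x=xh$, and $\rho(x)=\rho_0x^{m-1}$.

{\bf Step 1:} Realize the family on $X$ at scale $c$.

The functions $u_r$ descend to a resolution of $Z$. For $0\le j<q$, apply Lemma~\ref{lem:demailly} to $u_{j/q}$ on this resolution. Extend the resulting sections from $Z$ to $X$ by a linear operator, subtract a constant, and take the maximum with $-T$. We obtain $(1+k_0/k)\omega$-psh functions $f_j$ on $X$ with $-T\le f_j\le0$, such that $e^{kf_j}$ is $C$-Lipschitz on $Y$. Over $Z$ they satisfy
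\begin{equation}\label{eq:fj}
f_j\ge u_{j/q}+\psi_H/k-C,\qquad\int e^{\alpha k(f_j-u_{j/q})}dV\le C .
\end{equation}
Put $f_q=0$ and $\zeta=1-2k_0/k$, and define
\[
\varphi=\max_{0\le j\le q}\{\zeta f_j+(cj/q)\,h\}.
\]
This function is $\omega$-psh, with $\varphi\ge-T$ and $-C\le\sup\varphi\le0$. We have $\varphi_{[c]}\ge0$, and $\varphi^{cr}\ge\zeta f_j$ for $r\ge j/q$. By \eqref{eq:fj}, (P1) and (P2), $\E(\zeta f_j)\ge\E(u_{j/q})-o(T)$ on $W$. Since $u_r$ increases with $r$, the Riemann sums have error $O(T/q)$. So Proposition~\ref{prop:slice} and Lemma~\ref{lem:pullback} give
\begin{equation}\label{eq:Ephi}
\E(\varphi)\ge\rho_0c^m\Big(\int_0^1\E(u_r)\,r^{m-1}dr-o(T)\Big).
\end{equation}
By Corollary~\ref{cor:damped}, there is $v\in\PSH(\omega_\beta)$, admissible for $(\varphi,\mu_{\ep'})$, with
\begin{equation}\label{eq:Ev}
\E(v)\ge\Lambda\E(\varphi)-C .
\end{equation}
After truncating and subtracting a constant, we may assume that $v\ge-T-C$ and that its slices are nonpositive.

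{\bf Step 2:} Restrict admissibility to the slices of $v$.

Fix $r\in(0,1)$ and put $x=cr$. For $y\in E$, let $\hat f_r(y)$ be the value at $r$ of the least concave majorant of $j/q\mapsto\zeta f_j(y)$. Let $a(y)\in[0,qT]$ be its right derivative at $r$. Take local coordinates $(s,y)$ on $Y$, adapted to the snc divisor, with $E=\{s=0\}$. Consider the annulus
\[
t(y)\le-\log|s|^2\le t(y)+1,\qquad t(y)=a(y)/c+2kT .
\]
Let $\ell\le-1$ be a function on $E$ with logarithmic poles along the other components of the snc divisor. On the annulus, $f_j=f_j(y)+O(1)$ and $h=-t(y)+O(|\ell|)$. Hence
\[
\varphi-xh=\max_j\{\zeta f_j+c(j/q-r)h\}\le\hat f_r(y)+Cc(kT+|\ell|)+C .
\]
The function $v_{[x]}\le v-xh$ is uniformly quasi-psh. So the submean inequality and Jensen's inequality bound $e^{\beta(v^x-\hat f_r)(y)}$ by $Ce^{Cc(kT+|\ell|)}$ times the mean of $e^{\beta(v-\varphi)}$ over the annulus. Now $\mu$ is comparable to $\mu_E\wedge d\log|s|\wedge d\arg s$, and the damping factor is at least $e^{-C\ep'(t(y)+|\ell|)}$. Integrating in $y$ and using admissibility of $v$, we get
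\begin{equation}\label{eq:submean}
\int_Ee^{\beta(v^x-\hat f_r)+Cc\ell}\,\nu_E\le e^{o(T)} .
\end{equation}

{\bf Step 3:} Descend to $W$.

Apply Lemma~\ref{lem:demailly} to $v^x$ and $E\to W$, enlarging $k_0$ and $-\psi_H$ if necessary. This gives $\bar v$, and $w=\zeta\max\{\bar v,-T\}$ is $\omega_\beta$-psh on $W$. Concavity of $(u_r)$ gives $\hat f_r-u_r\le\max_j(\zeta f_j-u_{j/q})$. Therefore
\[
w-u_r\le(v^x-\hat f_r)+(\bar v-v^x)_++\max_j(f_j-u_{j/q})+o(T).
\]
The second and third terms have bounded exponential moments of order $k/C$ with respect to $\nu_E$, and $c|\ell|$ has one of order $1/(Cc)$. By \eqref{eq:submean} and H\"older's inequality, $\int e^{\beta'(w-u_r)}\nu_W\le e^{o(T)}$ for some $\beta'<\beta$ that is arbitrarily close to $\beta$. Since $|w-u_r|\le T$, the same holds with $\beta$. Thus $\E(w)\le\A_{\nu_W}(u_r)+o(T)$.

On the other hand, $v^x\le w-\psi_H/k+C$. By (P1), (P2) and Lemma~\ref{lem:pullback}, $\E(v^x)\le\rho(x)(\E(w)+o(T))+C$. Proposition~\ref{prop:slice} now gives
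\[
\E(v)\le\int_0^c\E(v^x)\,dx+C\le\rho_0c^m\Big(\int_0^1\A_{\nu_W}(u_r)\,r^{m-1}dr+o(T)\Big).
\]
Combine this with \eqref{eq:Ephi} and \eqref{eq:Ev}, and divide by the fixed constant $\rho_0c^m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:radial}]
{\bf Step 1:} Prove \eqref{eq:radial} for invariant families, with $\Lambda$ in place of $\Lambda'$.

Let $T_r=\max_{[r/2,2r]}\|w_\cdot\|$. Since $\|w_r\|$ is convex in $r$, we have $T_r\le\|w_{r/2}\|+\|w_{2r}\|$. Fix $R$ large, and let $0<a<b\le1$ with $b\le Ra$. On $[a,b]$, the slopes of $w_r$ lie between $-T_b/b$ and $2T_a/a$. Define $u_r=w_r+2T_b(r-b)/b$ on $[a,b]$. Extend it affinely on $[0,a]$ and $[b,2b]$, with $u_0=-3T_a-2T_b$ and $u_{2b}=0$. This family is concave, and $\|u_r\|\le3(T_a+T_b)$.

Rescale $[0,2b]$ to $[0,1]$ and apply Lemma~\ref{lem:scale} with $\eta=R^{-m}$. Both $\A_{\nu_W}$ and $\E$ are Lipschitz in the sup norm, so
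\[
\int_a^b\big(\A_{\nu_W}(w_r)-\Lambda\E(w_r)\big)\,r^{m-1}dr\ge-C_0(a^mT_a+b^mT_b)-C_Rb^m,
\]
with $C_0$ independent of $R$. Sum this over the intervals with endpoints $1,s,s/R,s/R^2,\dots$, and average over $s\in[1/R,1]$ with respect to $ds/(s\log R)$. The total error is at most
\[
C_0T_1+\frac{2C_0}{\log R}\int_0^1T_r\,r^{m-1}dr+C .
\]
For large $R$ this gives \eqref{eq:radial}.

{\bf Step 2:} Average a general family over $\Gamma$.

Solve $\MA(u_r)=e^{\beta(u_r-w_r)}\nu_W$. By (P4), the family $(u_r)$ is concave and $-\|w_r\|-C\le u_r\le C$. Let $\mathcal K$ be the set of concave families $(u'_r)$ of $\omega$-psh functions such that, for every $r$,
\[
\E(u'_r)=\E(u_r),\qquad\inf u_r\le u'_r\le\sup u_r,\qquad\M_{\mu_W}(u'_r)\le\M_{\mu_W}(u_r).
\]
By (G2), $\mathcal K$ is $\Gamma$-invariant. A psh geodesic is an envelope of subgeodesics, so it is increasing and concave in its endpoints. By (G3), $\mathcal K$ is therefore stable under geodesic interpolation.

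The space $(\cE^2,d_2)$ is a complete CAT(0) space \cite{DG18}. Embed $\mathcal K$ in a weighted $\ell^2$ product of copies of it, indexed by a dense sequence of values of $r$. The closure of $\mathcal K$ has a unique point $(\bar u_r)$ nearest to $0$, and this point is $\Gamma$-invariant. It extends to a concave family that satisfies the first two conditions. Put $\nu'=e^{\eta\psi}\mu_W$. By lower semicontinuity of $\M_{\nu'}$ and (P2), on the dense sequence we have
\begin{equation}\label{eq:average}
\M_{\nu'}(\bar u_r)\le\M_{\mu_W}(u_r)+C\eta\|w_r\|+C\le\M_{\nu_W}(u_r)+C\eta\|w_r\|+C .
\end{equation}

We drop the index $r$. For a measure $\nu$ on $W$, write
\[
Q_\nu=\frac\beta{V_{\omega_\beta}}(\A_\nu-\Lambda\E)=\M^\beta_\nu+\kappa\nE,\qquad\kappa=\beta\Big(1-\Lambda\frac{V_\omega}{V_{\omega_\beta}}\Big),
\]
with volumes computed on $W$. The number $\kappa$ is bounded independently of $\beta$. Let $P=\beta(\nE(u)-\nE(w))$. Lemma~\ref{lem:beta}(2) gives $P\ge\Ent_{\nu_W}(u)\ge-C$. So $\J(u)$ and $\J(\bar u)$ are at most $|\nE(w)|+C$. The same lemma then gives
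\[
\M_{\nu_W}(u)\le\M^\beta_{\nu_W}(w)+\ep_\beta|\nE(w)|+C,\qquad P\le Q_{\nu_W}(w)+C_1|\nE(w)|+C,
\]
with $C_1$ independent of $\beta$ and $\ep$. Since $\nE(\bar u)=\nE(w)+P/\beta$, Lemma~\ref{lem:beta}(1) and \eqref{eq:average} yield
\[
Q_{\nu'}(\bar u)\le(1+|\kappa|/\beta)\,Q_{\nu_W}(w)+\ep_\beta|\nE(w)|+C\eta\|w\|+C .
\]
By continuity, this holds for all $r$. Apply Step 1 to $(\bar u_r-C)$ and the measure $\nu'$, and rename $\eta$. This proves \eqref{eq:radial} with $\Lambda'=\Lambda+\ep_\beta/\beta$.
\end{proof}

\section{Coercivity of the Mabuchi functional}\label{sec:proof}

We construct a finite tree of strata, starting from $X$. On a stratum that is not minimal, apply Lemma~\ref{lem:fan} to one horizontal lc place. On a minimal stratum, which includes the case of $X$, apply it to each of $D_1,\dots,D_s$. The dimension drops at each step, so the process ends. The tree does not depend on $\beta$. We may therefore use a single $\Lambda'=\Lambda+\ep_\beta/\beta\ge\Lambda$ in Proposition~\ref{prop:radial} for all its minimal strata.

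\begin{proposition}\label{prop:induction}
Let $S$ be a stratum of depth $i$ in the tree, and let $\eta>0$. There are $r_0,C>0$ with the following property. Let $\Omega\subset\RR^i_{\ge0}$ be a convex body that contains $0$ and lies in the ball of radius $r_0$. Let $(u_\la)$ be a concave family of nonpositive $\omega^\la$-psh functions on the interior of $4\Omega$. Then
\begin{equation}\label{eq:induction}
\int_\Omega\A(u_\la)\,d\la\ge(\Lambda'+\eta)\int_\Omega\E(u_\la)\,d\la+C\int_{4\Omega\setminus\frac14\Omega}\E(u_\la)\,d\la-C .
\end{equation}
For $i=0$, this means that $\A(u)\ge(\Lambda'+\eta)\E(u)-C$ for bounded $u$ with $\sup u=0$.
\end{proposition}
\begin{proof}
We use descending induction on $i$. It suffices to obtain \eqref{eq:induction} with $C\eta$ in place of $\eta$. On each cone of the fan of an lc place, the slices $u_\la^x-C$ form a nonpositive concave family in $(\la,x)$, to which the induction hypothesis applies.

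{\bf Step 1:} The stratum is not minimal.

Let $D$ be the chosen horizontal place. Apply the induction hypothesis to each body $\{(\la,x)\in\Sigma:\la\in\Omega\}$, whose radius is at most $Cr_0$. Summing over $\Sigma$ gives \eqref{eq:induction}, by Propositions~\ref{prop:slice} and~\ref{prop:split}(1).

From now on, $S$ is minimal. For $0\le j\le s$, let $(*)_j$ be the statement that, for every $\ep>0$, the proposition holds with $\A$ replaced by $\A_\nu$, where $\nu=e^{\ep(\psi_{D_1}+\dots+\psi_{D_j})}\mu_S$. We must prove $(*)_0$.

{\bf Step 2:} Prove $(*)_s$.

For $i=0$, this is Corollary~\ref{cor:damped}. For $i>0$, Lemma~\ref{lem:descent} gives a concave family $(w_\la)$ on $W$ with
\[
\A_\nu(u_\la)-\Lambda'\E(u_\la)\ge\rho(\la)\big(\A_{\nu_W}(w_\la)-\Lambda'\E(w_\la)\big)-C\eta|\E(u_\la)|-C .
\]
Write $\la=r\la_0$, with $\la_0$ on the outer boundary of $\Omega$. The polynomial $\rho$ is homogeneous of degree $f$, and $f+i=m$. Hence $\rho(\la)\,d\la$ is the product of $r^{m-1}dr$ and a finite measure in $\la_0$. Apply Proposition~\ref{prop:radial} to $r\mapsto w_{r\la_0}$, with a parameter $\eta'$, and integrate over $\la_0$. By \eqref{eq:da}, for small $\eta'$ the term $\eta'\|w\|$ contributes at most $\eta\int_\Omega|\E(u_\la)|\,d\la+C$. By convexity, $\max_{[1/2,2]}\|w_{r\la_0}\|\le C\int_{1/4}^4\|w_{r\la_0}\|\,dr$. So \eqref{eq:da} bounds the remaining error by the last two terms of \eqref{eq:induction}.

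{\bf Step 3:} Show that $(*)_j$ implies $(*)_{j-1}$.

Put $D=D_j$, and let $\nu$ be the measure in $(*)_{j-1}$. Let $r_1,C_1$ be constants given by the induction hypothesis for the strata obtained from $D$. Choose $l\ge(1+C_1)/\eta$ and $r_1\gg c_1\gg\dots\gg c_l$, such that the intervals $I_k=[x_0(c_k,\eta),4c_k]$ are disjoint. Then take $r_0\ll c_l$, and small enough for $(*)_j$ to apply to each of the $l$ measures $\nu'$ in Proposition~\ref{prop:split}(2). These choices are independent of the family.

Let $T=\int_{4\Omega}|\E(u_\la)|\,d\la$ and $T_\partial=\int_{4\Omega\setminus\frac14\Omega}|\E(u_\la)|\,d\la$. By Proposition~\ref{prop:slice} and the pigeonhole principle, there is $k$ with
\begin{equation}\label{eq:pigeon}
(1+C_1)\int_{4\Omega}\int_{I_k}|\E(u_\la^x)|\,dx\,d\la\le\eta T+C .
\end{equation}
Apply Proposition~\ref{prop:split}(2) with $c=c_k$. The family $(u'_\la)$ is concave and $u_\la\le u'_\la\le0$. So $(*)_j$ gives
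\[
\int_\Omega\A_{\nu'}(u'_\la)\,d\la\ge(\Lambda'+\eta)\int_\Omega\E(u'_\la)\,d\la-CT_\partial-C .
\]
Next, apply the induction hypothesis to the bodies $\Sigma\cap(\Omega\times[0,c])$. In their error terms, either $\la\notin\frac14\Omega$ or $x\in[c/4,4c]\subset I_k$. By \eqref{eq:pigeon},
\[
\int_\Omega\int_0^c\A(u_\la^x)\,dx\,d\la\ge(\Lambda'+\eta)\int_\Omega\int_0^c\E(u_\la^x)\,dx\,d\la-\eta T-CT_\partial-C .
\]
Finally, \eqref{eq:splitE} and \eqref{eq:pigeon} give
\[
\int_\Omega\Big(\E(u'_\la)+\int_0^c\E(u_\la^x)\,dx\Big)d\la\ge\int_\Omega\E(u_\la)\,d\la-C\eta T-C .
\]
Insert these three inequalities in \eqref{eq:splitA}. Since $T\le\int_\Omega|\E(u_\la)|\,d\la+T_\partial$, we obtain $(*)_{j-1}$. The constants are uniform because $c$ ranges over a fixed finite set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:induction} to $X$ with $\eta=\beta^{-2}$. By the definition of $\Lambda$,
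\[
\M^\beta_\mu(\varphi)\ge(\delta'-\ep_\beta)\J(\varphi)-C
\]
for all bounded $\varphi$. This extends to $\cE^1$. Indeed, if $\varphi_j\searrow\varphi$, an $L^1$ limit of functions admissible for $\varphi_j$ is admissible for $\varphi$ by Fatou's lemma, and $\E$ is upper semicontinuous. Lemma~\ref{lem:beta}(1) now gives $\sigma\ge\delta'-\ep_\beta$. Since $\beta$ and $\delta'<\sigma^\NA$ are arbitrary, $\sigma\ge\sigma^\NA$.

The reverse inequality is the slope computation of \cite[Sections~3--4]{BHJ19}, of which we need only the upper bound. Let $\phi\in\cH^\NA$ be determined on $\cY$, with Fubini--Study ray $\phi_t$. Let $a_t$ be the ray of functions given by a smooth metric on the vertical divisor that defines $a_\cY$. Since the ray $\phi_t$ is a smooth metric on $\cY$,
\[
\log(\MA(\phi_t)/\mu)\le a_t+C-C\log|s|^2,
\]
where $s$ cuts out the horizontal negative part of $\mathcal D$. The integral of the last term against $\MA(\phi_t)$ is bounded, because this divisor meets the fibers properly. Hence $\limsup t^{-1}\Ent_\mu(\phi_t)\le\int a_\cY\,\MA(\phi)\le\int A\,\MA(\phi)$. The slopes of $\R$ and $\J$ are $\R^\NA(\phi)$ and $\J^\NA(\phi)$. So $\M\ge\delta\J-C$ implies $\M^\NA\ge\delta\J^\NA$, and $\sigma\le\sigma^\NA$.
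\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cone}]
With the interpolated reference metrics, the Mabuchi functional of $(X,(1-\ep)D)$ equals $(1-\ep)\M_{(X,D)}+\ep\M_X$. The functional $\M_{(X,D)}$ is coercive by Theorem~\ref{thm:main}, and $\M_X\ge-C(1+\J)$. This gives the uniform lower bound. Comparing a minimizer with the potential $0$ bounds its energy, and upper semicontinuity of $\E$ gives the last assertion.
\end{proof}

\end{document}
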